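\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hm}{\mathcal H^m}
\newcommand{\bA}{\mathbf A}
\newcommand{\bC}{\mathbf C}
\newcommand{\bP}{\mathbf P}
\newcommand{\bH}{\mathbf H}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bh}{\boldsymbol h}
\newcommand{\bk}{\boldsymbol k}
\newcommand{\de}{\,\mathrm d}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title{\L ojasiewicz--Simon inequalities for minimal networks\\ of any dimension in the varifold topology}
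\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove \L ojasiewicz--Simon inequalities for the area at compact minimal submanifolds with triple junctions, in every dimension and codimension. The competitors are arbitrary integral varifolds, they need only be close as measures, and the gradient may be measured by the total variation of the first variation. For planar networks we also obtain a global inequality with optimal exponent and constant.\\
We deduce that a Brakke flow approaching such a submanifold along one sequence of times converges to it. In dimension at least two, the inequalities fail in general if four sheets are allowed to meet.
\end{abstract}

\tableofcontents

\section{Introduction}

An \emph{$m$-dimensional network} is a compact subset $\Sigma$ of a Riemannian manifold $N$ made of smooth $m$-dimensional sheets, which meet in threes along junctions or end on a smooth boundary $\partial\Sigma$, see Definition~\ref{def:network}. Junctions and boundary may be absent. The network is \emph{minimal} if its sheets have zero mean curvature and form angles of $\frac23\pi$. Throughout, $N$ is $\R^n$ or a closed real-analytic Riemannian manifold of dimension $n$, and $1\le m<n$.

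For a minimal network of curves $\Gamma_*$ in $\R^2$, Pluda and Pozzetta \cite[Theorem 1.1]{PP} proved that
\begin{equation}\label{eq:PP}
|\mathrm L(\Gamma)-\mathrm L(\Gamma_*)|^{1-\theta}\le C\Big(\int_\Gamma|\bk|^2\de s\Big)^{1/2}
\end{equation}
for some undetermined $C>0$ and $\theta\in(0,\frac12]$, where $\mathrm L$ is the length and $\bk$ the curvature. Their competitor $\Gamma$ has the same graph and endpoints as $\Gamma_*$, is close to it in $H^2$, and is \emph{regular}, meaning that its edges meet in threes at angles $\frac23\pi$.

Our main result extends \eqref{eq:PP} to all dimensions and codimensions, and drops the assumptions on the topology, smoothness and angles of the competitor. Closeness is measured by the distance
\[
d(\mu,\mu'):=\sup\Big\{\int\phi\de\mu-\int\phi\de\mu'\ :\ \phi\in C^1(N),\ |\phi|\le1,\ |\nabla\phi|\le1\Big\}
\]
between finite measures. In this notation a varifold $V$ stands for its weight $\|V\|$, and $\Sigma$ for $\Hm\res\Sigma$.

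\begin{teo}\label{thm:main}
Let $\Sigma\subset N$ be an $m$-dimensional minimal network. There exist $C,\sigma>0$ and $\theta,\theta_0\in(0,\frac12]$ such that every integral $m$-varifold $V$ in $N$ with $d(V,\Sigma)\le\sigma$ satisfies
\begin{equation}\label{eq:L1}
\big|\|V\|(N)-\Hm(\Sigma)\big|^{1-\theta}\le C\,\|\delta V\|(N\setminus\partial\Sigma).
\end{equation}
If moreover $\delta V=-\bh\|V\|$ in $N\setminus\partial\Sigma$, then
\begin{equation}\label{eq:L2}
\big|\|V\|(N)-\Hm(\Sigma)\big|^{1-\theta_0}\le C\Big(\int|\bh|^2\de\|V\|\Big)^{1/2}.
\end{equation}
One can take $\theta_0=\frac12$ if $\Sigma$ has no nontrivial Jacobi fields. One can always take $\theta=\min\{\theta_0,\frac1m\}$ if $m\ne2$, and any $\theta\le\theta_0$ with $\theta<\frac12$ if $m=2$.
\end{teo}

Adding a small sphere to $\Sigma$ shows that $\theta\le\frac1m$ is necessary in \eqref{eq:L1}.

For smooth graphs over a smooth closed $\Sigma$, inequality \eqref{eq:L2} is due to Simon \cite{Si83}. Besides \cite{PP}, inequalities with junctions were proved for graphs over double bubbles in \cite{GG}, and for graphs over self-shrinking planar networks in \cite{PP2}. All these results start from a parametrization of the competitor that is small in a strong norm. No such parametrization exists here: for $m\ge2$ the first variation is too weakly controlled for the regularity theorems of Allard \cite{Al72} and Simon \cite{Si93} to apply to $V$.

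We show instead that $V$ agrees with a Lipschitz graph over $\Sigma$, junctions included, outside a set of small mass. For varifolds near a plane, approximations of this kind go back to \cite{Al72} and \cite[Chapter 5]{Br}. We then apply the regularity theorems to stationary blow-up limits, and find that the discarded mass is an \emph{arbitrarily small} multiple of the excess, plus a term controlled by $\delta V$. This error can be absorbed in a Lyapunov--Schmidt reduction modeled on \cite{Si83}. As in \cite{PP,GG}, our graphs have a tangential component that depends linearly on the normal one.

\medskip
In the original setting of \eqref{eq:PP}, a separate argument removes the closeness assumption altogether and gives the best exponent and constant.

\begin{teo}\label{thm:planar}
Let $\Gamma_*$ be a minimal planar network of curves over a connected graph, and let $\Gamma$ be any regular network of class $H^2$ with the same graph and endpoints. Then
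\begin{equation}\label{eq:planar}
0\le\mathrm L(\Gamma)-\mathrm L(\Gamma_*)\le c_0\,\mathrm L(\Gamma)^2\int_\Gamma|\bk|^2\de s
\end{equation}
with $c_0=9/\pi^2$. If the edges of $\Gamma$ and $\Gamma_*$ have the same cyclic order at each junction, as happens under the assumptions of \eqref{eq:PP}, then \eqref{eq:planar} holds with $c_0=1/(2\pi^2)$, and this constant is optimal.
\end{teo}

Theorem~\ref{thm:main} applies directly to the time slices of a weak mean curvature flow.

\begin{teo}\label{thm:flow}
Let $\Sigma$ be a minimal network and $\eps>0$. There is $\delta>0$ with the following property. Let $(\mu_t)_{t\ge0}$ be a Brakke flow with boundary $\partial\Sigma$ such that $d(\mu_0,\Sigma)\le\delta$ and $\mu_t(N)\ge\Hm(\Sigma)$ for all $t$. Then $d(\mu_t,\Sigma)\le\eps$ for all $t$, and $\mu_t$ converges in $d$ to an integral varifold of mass $\Hm(\Sigma)$ that is stationary in $N\setminus\partial\Sigma$. The rate is $O(t^{-\theta_0/(1-2\theta_0)})$ if $\theta_0<\frac12$, and exponential if $\theta_0=\frac12$.

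In particular, if any Brakke flow with boundary $\partial\Sigma$ satisfies $d(\mu_{t_k},\Sigma)\to0$ for some $t_k\to\infty$, then $d(\mu_t,\Sigma)\to0$ as $t\to\infty$.
\end{teo}

The mass bound in the first part cannot be omitted, since a Brakke flow may vanish suddenly. The counterparts for smooth planar flows are \cite[Theorems 1.2 and 5.3]{PP}; see \cite{MNPS} for the general theory of these flows. Our convergence is only weak. On the other hand, we use none of the parabolic regularity theorems near triple junctions, which concern planar flows \cite{TW}, smooth flows \cite{SW}, or flows with a structural condition on their slices \cite{ST}.

\medskip
One would like Theorem~\ref{thm:main} to hold at every stationary integral varifold. This is false for every $m\ge2$: as we observe in Section~\ref{sec:example}, it already fails at a union of smooth sheets of multiplicity one meeting in fours. We leave open the case of tetrahedral points, where the regularity theorem of \cite{CES} requires an additional hypothesis on the varifold.

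\bigskip
\textbf{Organization.} Section~\ref{sec:prelim} fixes the notation and states the known results we use. Section~\ref{sec:graphs} studies Lipschitz graphs over $\Sigma$. Theorems~\ref{thm:main}, \ref{thm:planar} and \ref{thm:flow} are proved in Sections~\ref{sec:LS}, \ref{sec:planar} and \ref{sec:flow}. Section~\ref{sec:example} contains the counterexample, and Appendix~\ref{sec:app} an elementary geometric lemma.

\section{Preliminaries}\label{sec:prelim}

\subsection{Networks and varifolds}

By Nash's theorem we regard $N$ as a smooth submanifold of some $\R^D$, with $D=n$ if $N=\R^n$. Balls are open and Euclidean, and $\omega_m$ is the volume of the unit ball of $\R^m$.

Write points of $\R^n$ as $(y,w)\in\R^{m-1}\times\R^{n-m+1}$. Fix unit vectors $e_1,e_2,e_3\in\R^{n-m+1}$ with sum zero, and set $T_i:=\R^{m-1}\times\R e_i$ and $T_i^+:=\R^{m-1}\times[0,\infty)e_i$. Let $\pi_i,\pi_i^\perp$ be the projections onto $T_i,T_i^\perp$. The \emph{model cones} are
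\[
\bP:=T_1,\qquad\bH:=T_1^+,\qquad\bY:=T_1^+\cup T_2^+\cup T_3^+ .
\]
The planes and half-planes displayed are their \emph{sheets}. The \emph{spine} of $\bH$ and $\bY$ is $\R^{m-1}\times\{0\}$. We let $\partial\bH$ be the spine, and $\partial\bP=\partial\bY=\emptyset$.

\begin{defn}\label{def:network}
A compact set $\Sigma\subset N$ is an \emph{$m$-dimensional network} if each of its points is the center of a smooth chart of $N$ in which $\Sigma$ is a model cone. The points of type $\bY$ form the \emph{junction set} $J$, and those of type $\bH$ form $\partial\Sigma$. The network is \emph{minimal} if its multiplicity one varifold $|\Sigma|$ is stationary in $N\setminus\partial\Sigma$.
\end{defn}

We fix a minimal network $\Sigma$ and finitely many such charts, each containing $\overline B_5$, whose balls $B_1$ cover $\Sigma$. Unless stated otherwise, constants depend only on $\Sigma$ and on fixed choices such as these. For a varifold $V$ in $N$, we write $\|\delta V\|$ for the total variation measure of $\delta V$ in $N\setminus\partial\Sigma$, extended by zero to $\partial\Sigma$.

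\subsection{Compactness and regularity}

In this subsection varifolds are $m$-dimensional and first variations are computed in $\R^D$.

\begin{lemma}[{\cite[8.3]{Al72}, \cite[2.5]{Me}}]\label{lem:density}
There are $c,\eta_0>0$, depending only on the dimensions, with the following property. If $W$ is an integral varifold in $B_r(p)$, $p\in\spt\|W\|$, and $\|\delta W\|(B_s(p))\le\eta_0\|W\|(B_s(p))^{1-1/m}$ for all $s<r$, then $\|W\|(B_r(p))\ge cr^m$.
\end{lemma}

\begin{lemma}\label{lem:compact}
Let $\Gamma_j$ be properly embedded $(m-1)$-submanifolds of $\R^D$ converging locally smoothly to such a submanifold $\Gamma$, where empty sets are allowed. Let $W_j$ be integral varifolds such that $\|W_j\|(B_R)+\|\delta W_j\|(B_R\setminus\Gamma_j)$ is bounded in $j$ for every $R$. Then a subsequence converges to an integral varifold.
\end{lemma}

\begin{proof}
Allard's theorem \cite[6.4]{Al72} applies outside $\Gamma$, so we only need to exclude mass on $\Gamma$. We argue as in \cite[3.1]{Al75}. Let $\rho=\dist(\cdot,\Gamma_j)$. The projection onto the normal space of $\Gamma_j$ has trace at least $1$ on every $m$-plane $S$. Hence, for nondecreasing $\psi\ge0$, locally near $\Gamma_j$ we have
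\[
\operatorname{div}_S(\psi(\rho)\nabla\rho)\ge\min\{\psi'(\rho),\psi(\rho)/\rho\}-C\psi(\rho).
\]
Test $\delta W_j$ with a cut-off of this field, letting $\psi$ vanish near $0$ and tend to $\min\{\rho/s,1\}$. This gives $\|W_j\|(B_R\cap\{\rho<s\})\le C_Rs$ for small $s$.
\end{proof}

The three cases of the next theorem are due to Allard \cite[Section 8]{Al72}, Allard \cite[Section 4]{Al75} and Simon \cite{Si93}. For the last one see also \cite{CES}.

\begin{teo}\label{thm:reg}
Let $\bC\subset\R^D$ be congruent to $\bP$, $\bH$ or $\bY$. Let $\Gamma_k$ be affine $(m-1)$-planes or empty sets converging locally to $\partial\bC$. Let $W_k$ be integral varifolds, stationary in $\R^D\setminus\Gamma_k$, with $\|W_k\|\to\Hm\res\bC$. Then for each $R>0$ and all large $k$ there are continuous maps $\Psi_k:\bC\cap B_{2R}\to\R^D$, converging to the identity in $C^1$ on each closed sheet, such that $W_k=|\Psi_k(\bC\cap B_{2R})|$ and $\Gamma_k=\Psi_k(\partial\bC\cap B_{2R})$ in $B_R$.
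\end{teo}

When $\bC$ is a half-plane, Allard's boundary theorem needs points of $\Gamma_k$ in $\spt\|W_k\|$. For large $k$ these exist near any given point of $\partial\bC$, because $|\bC|$ is not stationary there.

\section{Graphs over a minimal network}\label{sec:graphs}

\subsection{Graph parametrization}

Cutting $\Sigma$ along $J$ gives a compact manifold with boundary $\widehat\Sigma$. Let $t$ be the distance from the cut, and fix a small $\ell>0$. Locally over $J$, the region $\{t<2\ell\}$ consists of three sheets with Fermi coordinates $x_i(y,t)$, $y\in J$. Set $\nu_i:=\partial_tx_i$, so that $\sum_i\nu_i(y,0)=0$.

If $t\le\ell$, the \emph{stack} of $x_i(y,t)$ is $\{x_1(y,t),x_2(y,t),x_3(y,t)\}$. Every other point is its own stack. We take $\ell$ so small that $\{t\le2\ell\}$ misses $\overline B_5$ in the charts of type $\bP$ and $\bH$, and that stacks meeting $B_4$ in a chart have diameter less than $\frac14$.

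A section $u$ of the normal bundle of $\widehat\Sigma$ in $N$ is \emph{admissible} if it vanishes on $\partial\Sigma$ and if, at each $y\in J$, its three values are the normal projections of a single vector $\xi\perp T_yJ$. Fix a smooth function $\chi$ supported in $[0,\ell)$ with $\chi(0)=1$. Define $X_u:=u$ where $t>\ell$, and
\begin{equation}\label{eq:gauge}
X_u(x_i(y,t)):=u(x_i(y,t))+\frac23\chi(t)\Big\langle\sum_{l=1}^3\tilde u_l(y,t),\nu_i(y,0)\Big\rangle\nu_i(y,t),
\end{equation}
where $\tilde u_l(y,t)\in T_yN$ is the parallel transport of $u(x_l(y,t))$ along $x_l(y,\cdot)$. For admissible $u$ we have $\langle\sum_l\tilde u_l,\nu_i\rangle=\frac32\langle\xi,\nu_i\rangle$ at $t=0$, so $X_u=\xi$ on all three sheets. Thus
\[
F_u(x):=\exp_xX_u(x)
\]
is well defined on $\Sigma$. If $\|u\|_{\Lip}:=\|u\|_\infty+\|\nabla u\|_\infty$ is small, then $F_u$ is a bi-Lipschitz map onto $\Sigma_u:=F_u(\Sigma)$ that fixes $\partial\Sigma$.

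\begin{defn}\label{def:pert}
An \emph{$\eps$-perturbation} of a model cone $\bC$ is its image under a map
\[
(y,se_i)\mapsto\big(y,\,se_i+\gamma(y)+n_i(y,s)\big),
\]
where $\gamma:\R^{m-1}\to\R^{n-m+1}$ and $n_i:\R^m\to e_i^\perp$ are $\eps$-Lipschitz and bounded by $\eps$ on $B_5$. We require $\gamma=0$ unless $\bC=\bY$, and $n_i(y,0)=0$ unless $\bC=\bP$.
\end{defn}

\begin{lemma}\label{lem:graph}
In one of the charts, let $M$ be an $\eps$-perturbation of the model cone, with $\eps$ small. There is an admissible section $u$ over $\Sigma\cap B_3$ with $\|u\|_{\Lip}\le C\eps$ such that:
\begin{enumerate}
\item[(i)] the image of $F_u$ is contained in $M$ and contains $M\cap B_2$;
\item[(ii)] if $u'$ is a possibly locally defined section with small Lipschitz norm, then $u'=u$ at almost every point of $\Sigma\cap B_2$ whose stack is mapped into $M$ by $F_{u'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
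Letting $s$ range over $\R$ extends the $i$-th sheet of $M$ to the graph of a $C\eps$-Lipschitz map $\psi_i:T_i\to T_i^\perp$. For each stack $\{x_i\}$, indexed by the sheets containing its points, consider the system
\begin{equation}\label{eq:system}
\pi_i^\perp F_u(x_i)=\psi_i(\pi_iF_u(x_i))
\end{equation}
in the unknowns $u(x_i)$. The left side is smooth in the stack and in the unknowns, and vanishes for $u=0$. Its derivative in $u$ is invertible there, because the correction in \eqref{eq:gauge} is tangent to $T_i$. By the contraction principle \eqref{eq:system} has a unique small solution, and $\|u\|_{\Lip}\le C\eps$. Near $t=\ell$ the system decouples, so the two kinds of stack give the same solution.

On $\partial\Sigma$ the solution is $u=0$. For $y\in J$, the contraction principle also gives a small $\xi\perp T_yJ$ such that $\exp_y\xi$ lies on the graph of $\gamma$. The projections of $\xi$ solve \eqref{eq:system}. Hence $u$ is admissible, and $F_u$ maps $J$ into the graph of $\gamma$.

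In the coordinates $(y,s)$ of an extended sheet, $F_u$ is thus $C\eps$-close to the identity in Lipschitz norm, and it preserves $\{s=0\}$ if the cone has a spine. This gives (i).

For (ii), note that $F_{u'}$ maps the $i$-th sheet to a graph of small slope over $T_i$. This graph meets the other sheets of $M$ in a null set, since the tangent planes differ. So $u'$ solves \eqref{eq:system} on almost every stack in question.
\end{proof}

\subsection{First and second variations}

Let $\bA(u):=\Hm(\Sigma_u)$. Using the same coordinates $z$ near all points of a stack, we view $u$ locally as a vector-valued map on a ball or half-ball. In a suitable frame, admissibility means that its boundary values lie in a fixed linear subspace. The area integrand has the form $\mathcal L(z,u,\nabla u)$. Since the metric and the exponential map are analytic, $\mathcal L$ is a power series in $(u,\nabla u)$. Its coefficients are smooth in $z$, and for each $k$ their $C^k$ norms grow at most geometrically with the degree. In particular, for small $\|u\|_{\Lip}$,
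\begin{equation}\label{eq:third}
|\delta^3\bA(u)[b,v,v']|\le C\|b\|_{\Lip}\|v\|_{H^1}\|v'\|_{H^1}.
\end{equation}

Where $u=0$ and $\nabla u=\zeta$, the differential of $F_u$ on the $i$-th sheet is $\mathrm{id}+\nu_i\otimes\alpha_i+\zeta_i$, where the covector $\alpha_i$ is linear in $\zeta$. Its Jacobian is
\[
1+\alpha_i(\nu_i)+\tfrac12|\zeta_i|^2+O(|\zeta|^3).
\]
Hence $Q:=\delta^2\bA(0)$ satisfies the Legendre condition, and $Q[v,v]\ge c\|v\|_{H^1}^2-C\|v\|_{L^2}^2$. On the space $\mathscr H$ of admissible $H^1$ sections we have $\delta\bA(0)=0$, by minimality. The \emph{Jacobi fields} of $\Sigma$ are the elements of the kernel of $Q$ in $\mathscr H$. We set
\[
\|\delta\bA(u)\|_*:=\sup\{\delta\bA(u)[b]\ :\ b\text{ admissible},\ \|b\|_{\Lip}\le1\}.
\]

\begin{prop}\label{prop:reduction}
There are $\eps_0,c,C>0$ and $\theta_0\in(0,\frac12]$ such that every admissible $u$ with $\|u\|_{\Lip}\le\eps_0$ is a sum $u=\bar u+v$ of admissible sections with $\|\bar u\|_{C^1}\le C\|u\|_{L^2}$ and
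\begin{align}
c\|v\|_{H^1}^2&\le\delta\bA(u)[v],\label{eq:coercive}\\
|\bA(u)-\bA(0)|&\le C\|v\|_{H^1}^2+C\|\delta\bA(u)\|_*^{1/(1-\theta_0)}.\label{eq:graphLS}
\end{align}
If there are no nontrivial Jacobi fields, then $\theta_0=\frac12$.
\end{prop}

\begin{proof}
Let $K\subset\mathscr H$ be the finite-dimensional span of the eigensections of $Q$ with nonpositive eigenvalue. Let $K^\perp$ be its $L^2$-orthogonal complement in $\mathscr H$, on which $Q$ is coercive. Given data $(f_1,f_0)$, let $\mathcal G(f_1,f_0)$ be the unique $w\in K^\perp$ such that
\[
Q[w,v]=\int_{\widehat\Sigma}\langle f_1,\nabla v\rangle+\langle f_0,v\rangle\qquad\text{for all }v\in K^\perp.
\]
After adding to $f_0$ an element of $K$ bounded by the data, this identity holds for all $v\in\mathscr H$. Tangential difference quotients preserve admissibility, and the Legendre condition allows one to solve for the second normal derivative. So the usual $L^2$ regularity theory shows that the elements of $K$ are smooth and that $\mathcal G$ is bounded from $H^k\times H^k$ to $H^{k+1}$. Fix $k>m/2$, so that $H^k$ is an algebra and $H^{k+1}\subset C^1$.

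Write $\delta\bA(u)[v]=\int\langle f_1(u),\nabla v\rangle+\langle f_0(u),v\rangle$, where $f_1,f_0$ are the partial derivatives of the integrand. The map
\[
K\times(K^\perp\cap H^{k+1})\to K^\perp\cap H^{k+1},\qquad(a,w)\mapsto\mathcal G\big(f_1(a+w),f_0(a+w)\big),
\]
is analytic near the origin. It vanishes there, and its derivative in $w$ is the identity. The implicit function theorem gives an analytic family $u_a=a+w(a)$ with $u_0=0$ and $\delta\bA(u_a)=0$ on $K^\perp$. Let $f(a):=\bA(u_a)$. By \L ojasiewicz's inequality \cite{Lo},
\begin{equation}\label{eq:finite}
|f(a)-f(0)|^{1-\theta_0}\le C|\nabla f(a)|
\end{equation}
near $0$, for some $\theta_0\in(0,\frac12]$. The Hessian of $f$ at $0$ is $Q|_K$, so we may take $\theta_0=\frac12$ if $Q$ has no kernel.

Given $u$, let $a$ be its projection onto $K$, and put $\bar u:=u_a$ and $v:=u-u_a\in K^\perp$. By \eqref{eq:third}, if $\eps_0$ is small then $\delta^2\bA(u_a+sv)[v,v]$ is comparable to $\|v\|_{H^1}^2$ for $s\in[0,1]$. Since $\delta\bA(u_a)[v]=0$, integration in $s$ gives \eqref{eq:coercive} and $|\bA(u)-f(a)|\le C\|v\|_{H^1}^2$.

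Let $b:=\partial_eu_a$ for a unit vector $e\in K$, so that $\|b\|_{C^1}\le C$. Differentiating in $a$ the identity $\delta\bA(u_a)|_{K^\perp}=0$ gives $\delta^2\bA(u_a)[b,v]=0$. By Taylor's formula and \eqref{eq:third},
\[
|\partial_ef(a)|=|\delta\bA(u_a)[b]|\le|\delta\bA(u)[b]|+C\|v\|_{H^1}^2\le C\|\delta\bA(u)\|_*+C\|v\|_{H^1}^2 .
\]
Together with \eqref{eq:finite}, this proves \eqref{eq:graphLS}.
\end{proof}

\section{\L ojasiewicz--Simon inequalities among varifolds}\label{sec:LS}

In this section $V_j$ is a sequence of integral varifolds in $N$, with weights $\mu_j$, such that
\begin{equation}\label{eq:sequence}
d(V_j,\Sigma)\to0,\qquad\delta_j:=\|\delta V_j\|(N\setminus\partial\Sigma)\to0.
\end{equation}
The first variations in $N$ and in $\R^D$ differ by a measure bounded by $C\mu_j$. So $V_j\to|\Sigma|$ as varifolds, by Lemma~\ref{lem:compact}.

\subsection{Flatness at good points}

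Let $\mathcal T$ be the compact set of pairs $(x,S)$ such that $S$ is tangent at $x$ to a closed sheet of $\Sigma$. The \emph{tilt} of a pair $(p,S)$, consisting of a point and an $m$-plane, is its distance from $\mathcal T$. Let $Z_j(\lambda)$ be the set of points $p$ at which $(p,T_pV_j)$ has tilt greater than $\lambda$. Since the varifolds and their total masses converge,
\begin{equation}\label{eq:tiltzero}
\mu_j(Z_j(\lambda))\to0\qquad\text{for every }\lambda>0.
\end{equation}

Fix a small $r_0>0$. For $0<\eta\le\eta_0/2$ define
\begin{align*}
A_j(\eta)&:=\big\{p\in\spt\mu_j:\ \|\delta V_j\|(B_r(p))\le\eta\,\mu_j(B_r(p))^{1-1/m}\text{ for all }r<r_0\big\},\\
q_j(\eta)&:=\mu_j(N\setminus A_j(\eta)).
\end{align*}
If $m=1$, then $q_j(\eta)=0$ for large $j$. The Besicovitch covering theorem gives
\begin{equation}\label{eq:q}
q_j(\eta)\le C_\eta\,\delta_j^{m/(m-1)}\quad(m\ge2),\qquad q_j(\eta)\le C_\eta\int|\bh_j|^2\de\mu_j,
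\end{equation}
the latter when $V_j$ has mean curvature $\bh_j$. Indeed, a ball $B$ violating the defining condition has $\mu_j(B)\le(\|\delta V_j\|(B)/\eta)^{m/(m-1)}$. By H\"older's inequality it also has $\eta^2\mu_j(B)\le\mu_j(N)^{2/m}\int_B|\bh_j|^2\de\mu_j$.

For $r_0$ small and $j$ large, all balls of radius $r_0$ have small mass. The Euclidean first variation then satisfies the hypothesis of Lemma~\ref{lem:density}, and so
\begin{equation}\label{eq:lower}
\mu_j(B_r(p))\ge cr^m\qquad\text{for }p\in A_j(\eta),\quad r\le\min\{r_0,\dist(p,\partial\Sigma)\}.
\end{equation}
In particular $\dist(p,\Sigma)\to0$ uniformly for $p\in A_j(\eta)$.

We describe blow-ups by \emph{triples} $(x,\mu,\Gamma)$, consisting of a point, a Radon measure and a closed set in $\R^D$. Fix a distance on triples that induces convergence of the points, weak convergence of the measures and local Hausdorff convergence of the sets. Dilations act on the last two entries. A triple $(x,\|W\|,\Gamma)$ is \emph{stationary} if $\Gamma$ is empty or an affine $(m-1)$-plane, and $W$ is integral and stationary outside $\Gamma$.

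Let $\bC_x$ be the tangent cone of $\Sigma$ at $x$. Let $\mathscr C$ be the set of triples $(x,\Hm\res\bC,\partial\bC)$ such that $x\in\Sigma$, $0\in\bC$, and $\bC$ is a translate of $\bC_x$ or a plane $S$ with $(x,S)\in\mathcal T$. This set is compact and invariant under dilations. All triples close enough to $\mathscr C$ satisfy
\begin{equation}\label{eq:mass}
\tfrac14\omega_m\le\mu(B_1)\le\tfrac74\omega_m .
\end{equation}
We denote by $\Delta_j(p,r)$ the distance from $\mathscr C$ of $\big(p,\|(V_j-p)/r\|,(\partial\Sigma-p)/r\big)$. It is continuous in $r$.

\begin{lemma}\label{lem:flat}
Let $\eps>0$. For every sufficiently small $\lambda>0$ the following holds for large $j$. If $p\in A_j(\lambda)$, $0<r\le\lambda$, and
\begin{equation}\label{eq:tiltcond}
\mu_j(Z_j(\lambda)\cap B_s(p))\le\lambda\,\mu_j(B_s(p))
\end{equation}
for all $s\in(r,r_0)$, then $\Delta_j(p,r)\le\eps$.
\end{lemma}

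\begin{proof}
We may assume that $\eps$ is small. If the claim fails, then along a subsequence there are $\lambda_j\to0$ and $p_j,r_j$ that satisfy the hypotheses and have $\Delta_j(p_j,r_j)>\eps$. We may assume $p_j\to x\in\Sigma$.

Since $V_j\to|\Sigma|$, we have $\Delta_j(p_j,\rho_j)\to0$ for radii $\rho_j>r_j$ tending to zero slowly enough. Let $s_j$ be the largest radius in $[r_j,\rho_j]$ with $\Delta_j(p_j,s_j)=\eps$. As $\mathscr C$ is compact and dilation invariant, $\rho_j/s_j\to\infty$. So for every $R\ge1$ we have $\Delta_j(p_j,Rs_j)\le\eps$ for large $j$.

By \eqref{eq:mass} and Lemma~\ref{lem:compact}, the triples at scale $s_j$ subconverge to a triple $(x,\|W\|,\Gamma)$ at distance $\eps$ from $\mathscr C$. It is stationary, because $p_j\in A_j(\lambda_j)$ and $s_j\to0$. Its dilations by the factors $1/R\le1$ lie within $\eps$ of $\mathscr C$. By \eqref{eq:lower}, $0\in\spt\|W\|\cup\Gamma$. By \eqref{eq:tiltcond}, almost every tangent plane of $W$ belongs to the finite set $\{S:(x,S)\in\mathcal T\}$.

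For small $\eps$, Theorem~\ref{thm:reg} and the compactness of $\mathscr C$ show that in every ball $B_R$, $R\ge1$, the varifold $W$ is a $C^1$ deformation of a model cone, with boundary $\Gamma$. Its sheets are flat, since they have finitely many tangent planes. Hence $W=|\bC|$ and $\Gamma=\partial\bC$, where $\bC\ni0$ is one of the planes $S$ above, a translate of $\bC_x$, or a translate of $-\bC_x$ with $x\in J\cup\partial\Sigma$.

The triples $(x,\Hm\res(-\bC_x),\partial\bC_x)$ with $x\in J\cup\partial\Sigma$ form a compact set disjoint from $\mathscr C$. For small $\eps$, letting $R\to\infty$ therefore excludes the last case. So $(x,\|W\|,\Gamma)\in\mathscr C$, a contradiction.
\end{proof}

The next estimate provides the small factor that lets us absorb the approximation error.

\begin{lemma}\label{lem:goodlambda}
For every $\lambda>0$ there is $\lambda'\in(0,\lambda)$ with the following property. For every $\kappa>0$ there is $\eta>0$ such that, for large $j$,
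\[
\mu_j(Z_j(\lambda))\le\kappa\,\mu_j(Z_j(\lambda'))+q_j(\eta).
\]
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:reg} and the compactness of $\mathscr C$, there is a small $\eps>0$ with this property: for every stationary triple $(x,\|W\|,\Gamma)$ within $\eps$ of $\mathscr C$, the pair $(x,T_zW)$ has tilt less than $\lambda/2$ for $\|W\|$-almost every $z\in B_2$. Let $\lambda'<\lambda$ be given by Lemma~\ref{lem:flat} for this $\eps$, and let $\eta\le\lambda'$.

At $\mu_j$-almost every $p\in Z_j(\lambda)\cap A_j(\eta)$ the set $Z_j(\lambda')$ has $\mu_j$-density one. By left continuity in the radius, there is a largest $r(p)\in(0,r_0]$ such that the ball $B(p):=B_{r(p)}(p)$ satisfies
\begin{equation}\label{eq:stop}
\mu_j(Z_j(\lambda')\cap B(p))\ge\lambda'\mu_j(B(p)).
\end{equation}
By \eqref{eq:tiltzero} the masses of these balls tend to zero uniformly. Since their centers approach $\Sigma$, the radii also tend to zero uniformly.

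We claim that, given $\kappa'>0$, for $\eta$ small and $j$ large all these balls satisfy
\begin{equation}\label{eq:claim}
\mu_j(Z_j(\lambda)\cap B(p))\le\kappa'\mu_j(B(p)).
\end{equation}
Otherwise, along a subsequence, there are $\eta_j\to0$ and points $p_j\in A_j(\eta_j)$ violating \eqref{eq:claim}. By the maximality of $r(p_j)$ and Lemma~\ref{lem:flat}, for each $R\ge1$ we have $\Delta_j(p_j,Rr(p_j))\le\eps$ for large $j$. So the blow-ups at scale $r(p_j)$ subconverge as varifolds, and the limit triple is stationary and within $\eps$ of $\mathscr C$. By the choice of $\eps$, varifold convergence gives $\mu_j(Z_j(\lambda)\cap B(p_j))=o(r(p_j)^m)$. On the other hand $\mu_j(B(p_j))\ge\frac14\omega_mr(p_j)^m$ by \eqref{eq:mass}. This contradiction proves the claim.

By \eqref{eq:stop}, \eqref{eq:claim} and the Besicovitch theorem, $\mu_j(Z_j(\lambda)\cap A_j(\eta))\le C(\kappa'/\lambda')\,\mu_j(Z_j(\lambda'))$. It remains to choose $\kappa'=\kappa\lambda'/C$.
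\end{proof}

\subsection{Lipschitz approximation}

\begin{prop}\label{prop:approx}
There is $\lambda>0$ such that, for large $j$, there are admissible sections $u_j$ with $\|u_j\|_{\Lip}\le\eps_0$ and $\|u_j\|_\infty\to0$, for which the total variation $\beta_j$ of the signed measure $V_j-|\Sigma_{u_j}|$ satisfies
\begin{equation}\label{eq:approx}
\beta_j\le C\big(\lambda^{-1}\mu_j(Z_j(\lambda))+q_j(\lambda)\big).
\end{equation}
\end{prop}

\begin{proof}
We fix a small $\eps>0$ depending on $\eps_0$, then a small $\lambda$ depending on $\eps$, and then take $j$ large.

\emph{Step 1: the good set.} Let $G$ be the set of points of $A_j(\lambda)$ that satisfy \eqref{eq:tiltcond} for all $s<r_0$. It is closed, as one sees by passing to the limit in slightly smaller balls. By the Besicovitch theorem, $\mu_j(N\setminus G)$ is bounded by the right side of \eqref{eq:approx}, which tends to zero. Together with \eqref{eq:lower}, this shows that $G$ converges to $\Sigma$ in Hausdorff distance.

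By Lemma~\ref{lem:flat}, the choice of $\lambda$ makes $\Delta_j(p,r)$ as small as we wish for all $p\in G$ and $r\le\lambda$. By \eqref{eq:mass}, the density ratios at these points and scales lie in $[\frac14,\frac74]$. Since $V_j$ is integral, it follows that $\mu_j\res G=\Hm\res G$.

\emph{Step 2: approximation in a chart.} Work in one of the charts, with model cone $\bC$, and let $p\in G\cap\overline B_4$. At scales $r\le\lambda$ the chart is almost linear. Its differential sends the cones occurring in $\mathscr C$ to translates of $\bC$ or to planes $T_i$, and in any given ball such a plane also agrees with a translate of $\bC$. So we can choose a translate $\bC(p,r)\ni p$ of $\bC$ such that, in $B_{100r}(p)$ rescaled to unit size:
\begin{itemize}
\item $\mu_j$ is weakly as close as we wish to the area measure of $\bC(p,r)$, computed in the metric frozen at $p$;
\item $\partial\Sigma$ is as close as we wish to $\partial\bC(p,r)$.
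\end{itemize}
For $r>\lambda$, let $\bC(p,r)$ be the translate of $\bC$ through $p$ by a shortest vector. This vector tends to zero as $j\to\infty$. So the two properties also hold for $\lambda<r\le\frac1{100}$ when $j$ is large.

Two translates close to the same measure are locally close in Hausdorff distance. Hence the hypotheses of Lemma~\ref{lem:geom} hold for $G\cap\overline B_4$. The first property also gives
\begin{equation}\label{eq:fat}
\mu_j(B_{r/100}(x))\ge cr^m\qquad\text{for }x\in\bC(p,r)\cap B_r(p),\quad r\le\tfrac1{100}.
\end{equation}
Let $M\supset G\cap\overline B_4$ be the $C\eps$-perturbation given by Lemma~\ref{lem:geom}. We claim that
\begin{equation}\label{eq:holes}
\Hm(M\cap B_3\setminus G)\le C\mu_j(N\setminus G).
\end{equation}
Let $x\in M\cap B_3\setminus G$, let $p\in G$ be nearest to $x$, and set $\varrho:=|x-p|\le C\eps$. Choose $r\in2^{\mathbb Z}$ with $8\varrho<r\le16\varrho$. By Lemma~\ref{lem:geom}, $x$ lies within $C\eps r$ of $\bC(p,r)$. So \eqref{eq:fat} gives $\mu_j(B_{\varrho/2}(x))\ge c\varrho^m$. This ball misses $G$, while $\Hm(M\cap B_{3\varrho}(x))\le C\varrho^m$. Vitali's covering lemma now yields \eqref{eq:holes}.

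\emph{Step 3: gluing.} For each chart $\alpha$, Lemma~\ref{lem:graph} turns the perturbation $M^\alpha$ into a section $u^\alpha$. Let $\phi_\alpha$ be a fixed smooth partition of unity on $\Sigma$ subordinate to the balls $B_1$ of the charts. Then $u_j:=\sum_\alpha\phi_\alpha u^\alpha$ is admissible, and $\|u_j\|_{\Lip}\le C\eps\le\eps_0$.

By \eqref{eq:holes}, outside a set of measure at most $C\mu_j(N\setminus G)$, every point of $\Sigma\cap B_2$ in the chart $\alpha$ has its whole stack mapped into $G$ by $F_{u^\alpha}$. At almost every such point, Lemma~\ref{lem:graph}(ii) gives $u^{\alpha'}=u^\alpha$ whenever $\phi_{\alpha'}\ne0$, and hence $u_j=u^\alpha$. By Lemma~\ref{lem:graph}(i), the sets $F_{u^\alpha}(\Sigma\cap B_2)$ cover $G$. Therefore
\[
\Hm(\Sigma_{u_j}\setminus G)+\Hm(G\setminus\Sigma_{u_j})\le C\mu_j(N\setminus G).
\]
By Step 1, the varifolds $V_j$ and $|\Sigma_{u_j}|$ coincide over $G\cap\Sigma_{u_j}$. This proves \eqref{eq:approx}.

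Finally, $\beta_j\to0$, so $\Hm\res\Sigma_{u_j}\to\Hm\res\Sigma$. The maps $F_{u_j}$ are uniformly bi-Lipschitz, so every uniform subsequential limit $u$ of $u_j$ has $\Sigma_u\subset\Sigma$. Lemma~\ref{lem:graph}(ii) with $M=\bC$ gives $u=0$. Hence $\|u_j\|_\infty\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\theta_0$ be given by Proposition~\ref{prop:reduction}, and let $\theta$ be as in the statement. If \eqref{eq:L1} or \eqref{eq:L2} fails for every choice of $C$ and $\sigma$, there are counterexamples $V_j$ with $C=j$ and $\sigma=1/j$. They satisfy \eqref{eq:sequence}, and in the second case also $\|\bh_j\|_{L^2(\mu_j)}\to0$. It therefore suffices to prove the inequalities along such a sequence, for large $j$, with constants independent of $j$.

\emph{Step 1: the discarded mass.} Let $\lambda,u_j,\beta_j$ be given by Proposition~\ref{prop:approx}, and $\lambda'$ by Lemma~\ref{lem:goodlambda}. Write $u_j=\bar u_j+v_j$ as in Proposition~\ref{prop:reduction}, and set $E_j:=\|v_j\|_{H^1}^2$.

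We have $\|u_j\|_\infty+\|\bar u_j\|_{C^1}\to0$. So for large $j$, the tilt of $\Sigma_{u_j}$ at $F_{u_j}(x)$ can exceed $\lambda'$ only if $|\nabla v_j|\ge c\lambda'$ somewhere on the stack of $x$. Consequently
\[
\mu_j(Z_j(\lambda'))\le\beta_j+C(\lambda')^{-2}E_j .
\]
Combine this with \eqref{eq:approx} and Lemma~\ref{lem:goodlambda}, noting that $q_j$ is nonincreasing. As $\lambda$ and $\lambda'$ are fixed, we find that for every $\kappa>0$ there is $\eta>0$ with
\begin{equation}\label{eq:beta}
\beta_j\le\kappa E_j+Cq_j(\eta)\qquad\text{for large }j.
\end{equation}

\emph{Step 2: comparison of first variations.} For an admissible Lipschitz section $b$, define a vector field on $\Sigma_{u_j}$ by $Y_b\circ F_{u_j}:=\partial_sF_{u_j+sb}|_{s=0}$. It vanishes on $\partial\Sigma$. Extend it to a compactly supported vector field on $N$ with $\|Y_b\|_\infty\le C\|b\|_\infty$ and $\Lip Y_b\le C\|b\|_{\Lip}$.

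For smooth $Y$ with compact support in $N\setminus\partial\Sigma$ we have
\[
\int_{\Sigma_{u_j}}\operatorname{div}_{\Sigma_{u_j}}Y\de\Hm\le\int|Y|\de\|\delta V_j\|+C\beta_j\|\nabla Y\|_\infty .
\]
The field $Y_b$ is a uniform limit of such fields, with gradients bounded by $C\|b\|_{\Lip}$. The left side is continuous under weak-$*$ convergence of $Y\circ F_{u_j}$ in $W^{1,\infty}$. Hence
\begin{equation}\label{eq:transfer}
\delta\bA(u_j)[b]\le\int|Y_b|\de\|\delta V_j\|+C\beta_j\|b\|_{\Lip}.
\end{equation}
In particular $\|\delta\bA(u_j)\|_*\le C(\delta_j+\beta_j)$. Since $|\mu_j(N)-\bA(u_j)|\le\beta_j$, estimate \eqref{eq:graphLS} gives
\begin{equation}\label{eq:almost}
|\mu_j(N)-\Hm(\Sigma)|\le C(E_j+\beta_j)+C\delta_j^{1/(1-\theta_0)}.
\end{equation}
Now take $b=v_j$ in \eqref{eq:transfer}, and use \eqref{eq:coercive} and \eqref{eq:beta} with a small fixed $\kappa$. For the corresponding $\eta$ we obtain
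\begin{equation}\label{eq:excess}
E_j+\beta_j\le C\int|Y_{v_j}|\de\|\delta V_j\|+Cq_j(\eta).
\end{equation}

\emph{Step 3: proof of \eqref{eq:L2}.} Comparing $\mu_j$ with $\Hm\res\Sigma_{u_j}$ gives $\int|Y_{v_j}|^2\de\mu_j\le C(E_j+\beta_j)$. So \eqref{eq:excess}, \eqref{eq:q} and Young's inequality yield
\[
E_j+\beta_j\le C\|\bh_j\|_{L^2(\mu_j)}^2 .
\]
Since $\delta_j\le C\|\bh_j\|_{L^2(\mu_j)}$ and $1/(1-\theta_0)\le2$, estimate \eqref{eq:almost} proves \eqref{eq:L2}.

\emph{Step 4: proof of \eqref{eq:L1}.} The sections $v_j$ are uniformly Lipschitz. So $|v_j|\ge\frac12\|v_j\|_\infty$ on a set of measure at least $c\|v_j\|_\infty^m$. The Sobolev inequality gives
\[
\|v_j\|_\infty^{1+m/2^*}\le C\|v_j\|_{L^{2^*}}\le CE_j^{1/2},
\]
where $2^*=2m/(m-2)$ if $m\ge3$, $2^*$ is any finite exponent if $m=2$, and $2^*=\infty$ if $m=1$. In each case $\|v_j\|_\infty\le CE_j^\theta$, by our choice of $\theta$. Since $\theta\le1/m$, estimates \eqref{eq:excess} and \eqref{eq:q} give
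\[
E_j+\beta_j\le C\delta_jE_j^\theta+C\delta_j^{1/(1-\theta)}.
\]
By Young's inequality $E_j+\beta_j\le C\delta_j^{1/(1-\theta)}$. Since $\theta\le\theta_0$, estimate \eqref{eq:almost} proves \eqref{eq:L1}.\qed

\section{The sharp inequality for planar networks}\label{sec:planar}

We combine two known devices with a spectral bound. The first is the summation behind Maxwell's length formula \cite{GP}. The second is the continuity of the tangent angle modulo $\pi/3$, used for instance in \cite{INS}. The bound is Nicaise's inequality \cite{Ni}: on a connected metric graph of total length $L$, every continuous, piecewise $H^1$ function $\varphi$ with mean $\bar\varphi$ satisfies $\int(\varphi-\bar\varphi)^2\le\frac{L^2}{\pi^2}\int|\varphi'|^2$.

\begin{proof}[Proof of Theorem~\ref{thm:planar}]
Identify $\R^2$ with $\mathbb C$. Let $\gamma^l:[0,1]\to\mathbb C$ be the edges of $\Gamma$, with unit tangents $\tau^l$, and let $\tau_*^l$ be the constant unit tangents of $\Gamma_*$. Put $L:=\mathrm L(\Gamma)$ and $L_*:=\mathrm L(\Gamma_*)$.

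Call a family of unit complex numbers $c^l$ \emph{balanced} if, at each junction, its sum over the incoming edges equals its sum over the outgoing ones. For a balanced family, the junction terms cancel in
\[
\Lambda(c):=\sum_l\overline{c^l}\,\big(\gamma^l(1)-\gamma^l(0)\big).
\]
So $\Lambda(c)$ takes the same value for $\Gamma$ and $\Gamma_*$, and $|\Lambda(c)|\le\min\{L,L_*\}$. The choice $c=\tau_*$ gives $L_*\le L$.

Suppose that there is a continuous real function $\varphi$ on the graph such that $c^l:=\tau^le^{-\mathrm i\varphi}$ is constant on each edge. Then $c$ is balanced, because $\Gamma$ is regular. Moreover $|\varphi'|=|\bk|$ and $\Lambda(c)=\int_\Gamma e^{\mathrm i\varphi}\de s$. Therefore
\[
L_*\ge|\Lambda(c)|\ge\int_\Gamma\cos(\varphi-\bar\varphi)\de s\ge L-\frac12\int_\Gamma(\varphi-\bar\varphi)^2\de s\ge L-\frac{L^2}{2\pi^2}\int_\Gamma|\bk|^2\de s .
\]

The function $\tau^6$ is continuous on the graph. If $\int|\bk|<\pi/3$, it has winding number zero along every simple cycle, and we can define $\varphi$ by $\tau^6=e^{6\mathrm i\varphi}$. Otherwise $L\int|\bk|^2\ge\pi^2/9$, and \eqref{eq:planar} with $c_0=9/\pi^2$ follows from $L-L_*\le L$.

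If the cyclic orders agree, then $\tau/\tau_*$ is itself continuous. When $\int|\bk|<2\pi$, we take $\varphi$ to be its argument. Otherwise $L\le\frac{L^2}{4\pi^2}\int|\bk|^2$. So \eqref{eq:planar} holds with $c_0=1/(2\pi^2)$.

For optimality, let $\Gamma_*=[0,1]$ and let $\Gamma$ be the graph of $s\sin\pi x$. As $s\to0$ we have $L-L_*\sim\pi^2s^2/4$ and $\int|\bk|^2\sim\pi^4s^2/2$. So neither the constant nor the exponent can be improved.
\end{proof}

\section{Stability and convergence of Brakke flows}\label{sec:flow}

\begin{defn}
A \emph{Brakke flow with boundary $\partial\Sigma$} is a family $(\mu_t)_{t\ge0}$ of finite measures on $N$ with the following properties. For almost every $t$, $\mu_t$ is the weight of an integral varifold with mean curvature $\bh_t$ in $N\setminus\partial\Sigma$. The function $g(t):=\|\bh_t\|_{L^2(\mu_t)}$ is locally square integrable. For all $s<t$ and all bounded nonnegative $\phi\in C^1(N)$ with bounded gradient,
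\begin{equation}\label{eq:Brakke}
\int\phi\de\mu_t-\int\phi\de\mu_s\le\int_s^t\!\!\int\big(-\phi|\bh_\tau|^2+\langle\nabla\phi,\bh_\tau\rangle\big)\de\mu_\tau\de\tau .
\end{equation}
\end{defn}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
We follow the scheme of \cite{Si83}, with the distance $d$. We may assume $\delta<\eps\le\sigma\le1$. Let $e(t):=\mu_t(N)-\Hm(\Sigma)\ge0$, so that $e(0)\le\delta$. By \eqref{eq:Brakke} with $\phi=1$, we have $\int_s^tg^2\le e(s)-e(t)$. In particular $e$ is nonincreasing and $e'\le-g^2$ almost everywhere. Applying \eqref{eq:Brakke} to $1\pm\phi$, with $\phi$ as in the definition of $d$, gives
\begin{equation}\label{eq:move}
d(\mu_s,\mu_t)\le e(s)-e(t)+C\int_s^tg .
\end{equation}

Let $T:=\inf\{t:d(\mu_t,\Sigma)>\eps\}$. By \eqref{eq:L2}, $e^{1-\theta_0}\le Cg$ for almost every $t<T$. Hence $g\le-C(e^{\theta_0})'$ at almost every such time with $e>0$. Once $e$ vanishes, $g=0$ almost everywhere. As $e^{\theta_0}$ is nonincreasing,
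\begin{equation}\label{eq:length}
\int_s^tg\le Ce(s)^{\theta_0}\qquad\text{for }s<t\le T.
\end{equation}
If $T<\infty$, then $\int_T^{T+1}g\le\delta^{1/2}$. So \eqref{eq:move} and \eqref{eq:length} give $d(\mu_t,\Sigma)\le C\delta^{\theta_0}$ for all $t\le T+1$. For small $\delta$ this contradicts the definition of $T$. Thus $T=\infty$.

It follows that $e'\le-ce^{2-2\theta_0}$ almost everywhere. So $e(t)=O(t^{-1/(1-2\theta_0)})$ if $\theta_0<\frac12$, and $e$ decays exponentially if $\theta_0=\frac12$. Since $d(\mu_s,\mu_t)\le Ce(s)^{\theta_0}$ for $s<t$, the flow converges at the stated rate to a measure of mass $\Hm(\Sigma)$. Lemma~\ref{lem:compact}, applied along times at which $g\to0$, shows that the limit is the weight of an integral varifold stationary in $N\setminus\partial\Sigma$.

Finally, suppose that $d(\mu_{t_k},\Sigma)\to0$ for some $t_k\to\infty$. The mass is nonincreasing, so $\mu_t(N)\ge\Hm(\Sigma)$ for all $t$. For each $\eps$ we may then apply the first part to the flow restarted at a large time $t_k$.
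\end{proof}

\section{Failure at a junction of four sheets}\label{sec:example}

\begin{prop}
For every $m\ge2$ there are a closed analytic manifold $N$ and a stationary multiplicity one varifold $|\Sigma|$ in $N$, made of four smooth sheets with a common smooth boundary, at which \eqref{eq:L1} and \eqref{eq:L2} fail for every choice of the constants and exponents.
\end{prop}

\begin{proof}
Lawson's surfaces $\xi_{1,k}\subset\mathbb S^3$ \cite{La} are closed, embedded and minimal, and their area is strictly less than $8\pi$ \cite{Ku}. As $k\to\infty$ they converge as varifolds to the union $\Sigma$ of two orthogonal great spheres, see \cite{Ka,HHT}. This union consists of four hemispheres with a common boundary circle, and its area is $8\pi$. So for $V=|\xi_{1,k}|$ the right sides of \eqref{eq:L1} and \eqref{eq:L2} vanish, while the left sides do not. For $m>2$, take the product with a flat torus of dimension $m-2$.
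\end{proof}

\appendix
\section{A geometric tool}\label{sec:app}

The next lemma says that a set which follows translates of one model cone at all scales lies in a Lipschitz perturbation of that cone. All radii in this appendix belong to $2^{\mathbb Z}$.

\begin{lemma}\label{lem:geom}
Let $\bC$ be a model cone, let $\eps$ be small, and let $G\subset B_5\subset\R^n$ be nonempty. Suppose that for each $p\in G$ and each radius $r$ we are given a translate $\bC(p,r)=\bC+(0,a(p,r))$ containing $p$, such that:
\begin{enumerate}
\item[(a)] if $|p-p'|\le r$ and $r'\in\{r,r/2\}$, then every point of $B_{10r}(p)$ in one of $\bC(p,r)$, $\bC(p',r')$ is within $\eps r$ of the other;
\item[(b)] $|a(p,r)|\le\eps r$ if $r\ge1$, and also if $\partial\bC(p,r)$ meets $\overline B_{3r}(p)$.
\end{enumerate}
Then $G$ is contained in a $C\eps$-perturbation $M$ of $\bC$ such that $M\cap B_{r/4}(p)$ lies within $C\eps r$ of $\bC(p,r)$, for all $p\in G$ and all $r$.
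\end{lemma}

\begin{proof}
If $\bC=\bP$, then (a) gives $|\pi_1^\perp(p-p')|\le2\eps|p-p'|$ on $G$, and a Lipschitz extension suffices. So let $\bC$ be $\bH$ or $\bY$, and write $p=(y_p,w_p)$.

\emph{Step 1: the last scale at which $p$ sees the spine.} If the spine of $\bC(p,r)$ meets $\overline B_{3r}(p)$, then, with the notation of (a),
\begin{equation}\label{eq:spine}
|a(p,r)-a(p',r')|\le C\eps r .
\end{equation}
For $\bY$, compare corresponding sheets at distance $r$ from the spine; this bounds the component of the difference orthogonal to each $e_i$. For $\bH$, compare each boundary with the other half-plane.

Let $\rho_p$ be the largest $r$ for which the spine of $\bC(p,r)$ misses $\overline B_r(p)$, and let $\rho_p:=0$ if there is none. By (b), $\rho_p\le4$. By \eqref{eq:spine}, the spine of $\bC(p,r)$ meets $\overline B_{3r}(p)$ for all $r\ge\rho_p$. Put $a_p:=a(p,\rho_p)$ if $\rho_p>0$, and $a_p:=\lim_{r\to0}a(p,r)=w_p$ otherwise. Summing \eqref{eq:spine} over scales gives
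\begin{equation}\label{eq:above}
|a_p-a(p,r)|\le C\eps r\qquad\text{for }r\ge\rho_p .
\end{equation}
In particular $|a_p|\le C\eps$. Moreover $w_p=a_p+s_pe_{i(p)}$ for some index $i(p)$ and some $s_p\in[\rho_p,3\rho_p]$. At smaller scales,
\begin{equation}\label{eq:below}
\bC(p,r)\cap B_r(p)=(p+T_{i(p)})\cap B_r(p)\qquad\text{for }r\le\rho_p .
\end{equation}
This holds for $r=\rho_p$, because the other sheets are no closer to $p$ than the spine is. If it holds for $r$, then by (a) the cone $\bC(p,r/2)$ is $\eps r$-close to $p+T_{i(p)}$ in $B_{9r/10}(p)$. So its spine misses $\overline B_{r/2}(p)$, and its sheet through $p$ is parallel to $T_{i(p)}$. This proves \eqref{eq:below} by induction.

\emph{Step 2: the spine of $M$.} By \eqref{eq:spine} and \eqref{eq:above},
\begin{equation}\label{eq:twopoint}
|a_p-a_{p'}|\le C\eps\big(|p-p'|+\rho_p+\rho_{p'}\big).
\end{equation}
Since $|w_p-w_{p'}|\le|a_p-a_{p'}|+3\rho_p+3\rho_{p'}$, we may replace $|p-p'|$ by $|y_p-y_{p'}|$ in \eqref{eq:twopoint}, with a larger constant $C_1$. For $\bC=\bY$, define $\gamma$ componentwise by
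\[
\gamma^l(y):=\inf_{p\in G}\big(a_p^l+C_1\eps(|y-y_p|+\rho_p)\big).
\]
Then $\gamma$ is $C\eps$-Lipschitz, and
\begin{equation}\label{eq:gamma}
|\gamma(y_p)-a_p|\le C\eps\rho_p .
\end{equation}
For $\bC=\bH$, hypothesis (b) gives \eqref{eq:gamma} with $\gamma:=0$.

\emph{Step 3: the sheets of $M$.} Let $p\ne p'$ have the same index $i$. We claim that
\[
|\pi_i^\perp(p-p')|\le C\eps|p-p'| .
\]
Choose $r$ with $2|p-p'|<r\le4|p-p'|$. If $r\le\max\{\rho_p,\rho_{p'}\}$, the claim follows from (a) and \eqref{eq:below}. Otherwise it follows from \eqref{eq:twopoint}, because $|\pi_i^\perp(p-p')|\le|a_p-a_{p'}|$.

Write $w_p-\gamma(y_p)=t_pe_i+n_p$ with $n_p\perp e_i$. By \eqref{eq:gamma}, $t_p\ge\rho_p/2$ and $|n_p|\le C\eps\rho_p$. By the claim, $|n_p-n_{p'}|\le C\eps(|y_p-y_{p'}|+|t_p-t_{p'}|)$. So the function equal to $n_p$ at $(y_p,t_p)$ and to $0$ on $\R^{m-1}\times\{0\}$ is $C\eps$-Lipschitz. Extend it to $n_i:\R^m\to e_i^\perp$. The maps $\gamma$ and $n_i$ define a $C\eps$-perturbation $M\supset G$.

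\emph{Step 4: comparison with $\bC(p,r)$.} The map in Definition~\ref{def:pert} differs from the identity by a $C\eps$-Lipschitz map. So $M\cap B_{r/4}(p)$ lies within $C\eps r$ of the translate $\bC':=\bC+(0,\gamma(y_p)+n_p)$.

If $r\ge\rho_p$, then $\bC'$ differs from $\bC(p,r)$ by a translation of size at most $C\eps r$, by \eqref{eq:above} and \eqref{eq:gamma}. If $r<\rho_p$, then $t_p\ge r$. In this case both $\bC'$ and $\bC(p,r)$ agree with $p+T_{i(p)}$ in $B_r(p)$, by \eqref{eq:below}. This proves the last assertion.
\end{proof}

\begin{thebibliography}{99}
\addcontentsline{toc}{section}{References}

\bibitem{Al72} W.~K. Allard. On the first variation of a varifold. \emph{Ann. of Math.} 95 (1972), 417--491.

\bibitem{Al75} W.~K. Allard. On the first variation of a varifold: boundary behavior. \emph{Ann. of Math.} 101 (1975), 418--446.

\bibitem{Br} K.~A. Brakke. \emph{The Motion of a Surface by Its Mean Curvature}. Princeton University Press, 1978.

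\bibitem{CES} M. Colombo, N. Edelen, L. Spolaor. The singular set of minimal surfaces near polyhedral cones. \emph{J. Differential Geom.} 120 (2022); arXiv:1709.09957.

\bibitem{GG} H. Garcke, M. G\"o\ss wein. Non-linear stability of double bubbles under surface diffusion. \emph{J. Differential Equations} 302 (2021); arXiv:1910.01041.

\bibitem{GP} E.~N. Gilbert, H.~O. Pollak. Steiner minimal trees. \emph{SIAM J. Appl. Math.} 16 (1968), 1--29.

\bibitem{HHT} L. Heller, S. Heller, M. Traizet. Area estimates for high genus Lawson surfaces via DPW. \emph{J. Differential Geom.} 124 (2023), 1--35.

\bibitem{INS} T. Ilmanen, A. Neves, F. Schulze. On short time existence for the planar network flow. \emph{J. Differential Geom.} 111 (2019), 39--89.

\bibitem{Ka} N. Kapouleas. Doubling and desingularization constructions for minimal surfaces. In \emph{Surveys in Geometric Analysis and Relativity}, International Press, 2011; arXiv:1012.5788.

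\bibitem{Ku} R. Kusner. Comparison surfaces for the Willmore problem. \emph{Pacific J. Math.} 138 (1989), 317--345.

\bibitem{La} H.~B. Lawson. Complete minimal surfaces in $S^3$. \emph{Ann. of Math.} 92 (1970), 335--374.

\bibitem{Lo} S. \L ojasiewicz. \emph{Ensembles semi-analytiques}. IH\'ES notes, 1965.

\bibitem{MNPS} C. Mantegazza, M. Novaga, A. Pluda, F. Schulze. Evolution of networks with multiple junctions. arXiv:1611.08254.

\bibitem{Me} U. Menne. Some applications of the isoperimetric inequality for integral varifolds. \emph{Adv. Calc. Var.} 2 (2009), 247--269.

\bibitem{Ni} S. Nicaise. Spectre des r\'eseaux topologiques finis. \emph{Bull. Sci. Math.} 111 (1987), 401--413.

\bibitem{PP} A. Pluda, M. Pozzetta. \L ojasiewicz--Simon inequalities for minimal networks: stability and convergence. \emph{Math. Ann.} 389 (2024); arXiv:2204.08921.

\bibitem{PP2} A. Pluda, M. Pozzetta. On the uniqueness of nondegenerate blowups for the motion by curvature of networks. arXiv:2204.11675.

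\bibitem{SW} F. Schulze, B. White. A local regularity theorem for mean curvature flow with triple edges. \emph{J. Reine Angew. Math.} 758 (2020); arXiv:1605.06592.

\bibitem{Si83} L. Simon. Asymptotics for a class of non-linear evolution equations, with applications to geometric problems. \emph{Ann. of Math.} 118 (1983), 525--571.

\bibitem{Si93} L. Simon. Cylindrical tangent cones and the singular set of minimal submanifolds. \emph{J. Differential Geom.} 38 (1993), 585--652.

\bibitem{ST} S. Stuvard, Y. Tonegawa. The epsilon-regularity theorem for Brakke flows near triple junctions. arXiv:2510.02969.

\bibitem{TW} Y. Tonegawa, N. Wickramasekera. The blow up method for Brakke flows: networks near triple junctions. \emph{Arch. Ration. Mech. Anal.} 221 (2016); arXiv:1504.01212.

\end{thebibliography}

\end{document}
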